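\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\gtop}{g_4^{\rm top}}
\newcommand{\gT}{g_{\rm T}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title[Taylor's bound is sharp in a stable range]{Taylor's lower bound for the topological slice genus is sharp in a stable range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Taylor's invariant is the best lower bound for the slice genus of a knot that can be read off a Seifert matrix. We prove that it equals the topological slice genus whenever the Alexander polynomial has no multiple root on the unit circle and twice the invariant exceeds the Nakanishi index by at least three. In this range, the topological slice genus depends only on the algebraic concordance class, and it is realized by a surface in the $3$-sphere capped off with one Freedman disc.
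\end{abstract}
\maketitle

\section{Introduction}
Let $K\subset S^3$ be a knot. Its \emph{topological slice genus} $\gtop(K)$ is the least genus of an oriented, locally flat surface in $B^4$ bounded by $K$. Let $V$ be a Seifert matrix of size $2h$ for $K$, and let $z$ be the largest rank of a subgroup of $\Z^{2h}$ on which the bilinear form $V$ vanishes identically. \emph{Taylor's invariant} is
\[\gT(K)=h-z.\]
It depends only on the algebraic concordance class of $K$, and it is the optimal lower bound for the slice genus in terms of $V$~\cite{Taylor}; see~\cite{FL18} and~\cite[Theorem~5.6]{OF} for the locally flat setting. In the other direction, Feller~\cite{Feller} bounded $\gtop$ by the degree of the Alexander polynomial $\Delta_K$. Thus
\[\gT(K)\leq\gtop(K)\leq\tfrac12\deg(\Delta_K).\]
The first inequality can be strict, by Casson and Gordon~\cite{CG}, and the difference can be arbitrarily large, by Gilmer~\cite{Gilmer}. We show that this happens only if $\gT$ is small compared with the number of generators of the Alexander module, or if $\Delta_K$ has a multiple root on the unit circle.

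Write $m(K)$ for the \emph{Nakanishi index}, the least number of generators of the Alexander module over $\Lambda=\Z[t^{\pm1}]$. For $\omega\in S^1\setminus\{1\}$, write $\sigma_\omega(K)$ and $\eta_\omega(K)$ for the signature and the nullity of $(1-\omega)V+(1-\overline\omega)V^T$.

\begin{thm}\label{thm:main}
Let $K$ be a knot with $2\gT(K)\geq m(K)+3$. If $\Delta_K$ has no multiple root on the unit circle, then
\[\gtop(K)=\gT(K).\]
More generally, this holds if $|\sigma_\omega(K)|+\eta_\omega(K)\leq2\gT(K)$ for each multiple root $\omega$ of $\Delta_K$ on the unit circle.
\end{thm}

The genus of $K$ and the degree of $\Delta_K$ play no role in the hypotheses. For knots with cyclic Alexander module, such as two-bridge knots, the required inequality is just $\gT(K)\geq2$. Theorem~\ref{thm:main} does not determine $\gtop$ below its threshold; in particular, it does not decide sliceness. A threshold that grows linearly with $m(K)$ is unavoidable, as we show in Section~\ref{sec:example}.

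The surfaces we need come from the following statement about the $3$-sphere.

\begin{prop}\label{prop:surface}
Let $K$ be a knot and let $g$ be an integer such that
\begin{itemize}
\item $g\geq\gT(K)$,
\item $2g\geq m(K)+3$, and
\item $2g\geq|\sigma_\omega(K)|+\eta_\omega(K)$ for all $\omega\in S^1\setminus\{1\}$.
\end{itemize}
Then $S^3$ contains a connected, oriented surface of genus $g$ whose boundary consists of $K$ and a knot with Alexander polynomial $1$.
\end{prop}

Proposition~\ref{prop:surface} is proved in Section~\ref{sec:proof} by arithmetic methods. We pass from it to the $4$-ball as in~\cite{Feller}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\omega\in S^1\setminus\{1\}$. We claim that
\begin{equation}\label{eq:simple}
|\sigma_\omega(K)|+\eta_\omega(K)\leq2\gT(K)\quad\text{unless $\omega$ is a multiple root of $\Delta_K$.}
\end{equation}
If $\Delta_K(\omega)\neq0$, then $(1-\omega)V+(1-\overline\omega)V^T$ is non-singular of size $2h$ and vanishes on a subspace of dimension $h-\gT(K)$. This gives~\eqref{eq:simple}. At a simple root, the nullity is $1$ and the determinant changes sign. The signatures on the two sides of $\omega$ are therefore $\sigma_\omega(K)+1$ and $\sigma_\omega(K)-1$, and~\eqref{eq:simple} follows from the first case.

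Hence Proposition~\ref{prop:surface} applies with $g=\gT(K)$. By Freedman's theorem, a knot with Alexander polynomial $1$ bounds a locally flat disc in $B^4$~\cite{Freedman},~\cite[11.7B]{FQ}. Attach such a disc to the surface of Proposition~\ref{prop:surface} and push the interior of the union into $B^4$. This shows $\gtop(K)\leq\gT(K)$.
\end{proof}

The closest earlier work is that of Feller and Lewark~\cite{FL18,FL19}. They call the least genus of a surface as in Proposition~\ref{prop:surface} the algebraic genus. Building on Borodzik and Friedl~\cite{BF1}, they characterize it by the size of Hermitian presentation matrices of the Blanchfield pairing, and we use this characterization. The least size of such a matrix was determined over $\mathbb{R}[t^{\pm1}]$ in~\cite{BF2}; for recent work over $\Lambda$, see~\cite{BP}. Lewark and McCoy compared the algebraic genus with Taylor's invariant for prime knots with at most twelve crossings~\cite{LM}. The upper bound is known to meet the signature bound on special families, such as torus knots on three strands~\cite{BBL}; see also~\cite{BFLL}. Signatures alone do not suffice, even for positive $3$-braid knots~\cite{Yanagida}. Our proof uses $\gT$ only through a Hermitian form over $\Q(t)$, a point of view taken for lower bounds by Livingston~\cite{Livingston}.

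\section{Applications}\label{sec:app}
Proposition~\ref{prop:surface} and~\eqref{eq:simple} give the following for every knot $K$ whose Alexander polynomial has no multiple root on the unit circle:
\begin{equation}\label{eq:max}
\gT(K)\leq\gtop(K)\leq\max\left\{\gT(K),\left\lceil\tfrac{m(K)+3}{2}\right\rceil\right\}.
\end{equation}
A knot with bridge number $b$ has $m(K)\leq b-1$, so we obtain the following.

\begin{corollary}
Suppose that $\Delta_K$ has no multiple root on the unit circle. If the Alexander module of $K$ is cyclic, then
\[\max\{\gtop(K),2\}=\max\{\gT(K),2\}.\]
If $K$ has bridge number $b$ and $|\sigma_\omega(K)|\geq b+2$ for some $\omega$, then $\gtop(K)=\gT(K)$.\qed
\end{corollary}

The numbers $\gtop(K\#{-J})$ and $\gT(K\#{-J})$ are the natural distances between $K$ and $J$ in the topological and in the algebraic concordance group. Applying~\eqref{eq:max} to $K\#{-J}$ shows that the map from the first group to the second often preserves distances exactly.

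\begin{corollary}
Let $K$ and $J$ have cyclic Alexander modules, and suppose that $\Delta_K\Delta_J$ has no multiple root on the unit circle. If $\gT(K\#{-J})\geq3$, then the least genus of a locally flat cobordism between $K$ and $J$ is $\gT(K\#{-J})$.\qed
\end{corollary}

In the range of Theorem~\ref{thm:main}, nothing is gained by allowing surfaces whose complement has non-abelian fundamental group. Indeed, Proposition~\ref{prop:surface} and the theorem of Feller and Lewark recalled below as Theorem~\ref{thm:FL} give the following.

\begin{corollary}
Let $K$ be as in Theorem~\ref{thm:main} and put $g=\gtop(K)$. Then $K$ bounds a locally flat surface $F\subset B^4$ of genus $g$ with $\pi_1(B^4\setminus F)\cong\Z$. Moreover, $K$ can be turned into a knot with Alexander polynomial $1$ by changing $g$ positive and $g$ negative crossings.\qed
\end{corollary}

Finally, every knot enters the range of Theorem~\ref{thm:main} after one connected sum. Let $T_n$ denote the torus knot $T(2,2n+1)$.

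\begin{corollary}
For every knot $K$ and all sufficiently large $n$,
\[\gtop(K\#T_n)=\gT(K\#T_n).\]
In particular, if $K$ is algebraically slice, then $\gtop(K\#T_n)=n$ for all large $n$.
\end{corollary}
\begin{proof}
Let $h$ be the genus of $K$. Then $m(K\#T_n)\leq2h+1$. Since $|\sigma_{-1}(T_n)|=2n$, we have $2\gT(K\#T_n)\geq2n-2h$.

The roots of $\Delta_{T_n}$ are simple, with arguments $\pm\frac{(2j-1)\pi}{2n+1}$ for $1\leq j\leq n$. So a multiple root of $\Delta_K\Delta_{T_n}$ on the unit circle is one of the finitely many roots $\omega=e^{\pm i\theta}$ of $\Delta_K$. These have $0<\theta<\pi$, because $\Delta_K(\pm1)$ is odd. The signature of $T_n$ vanishes near $1$ and jumps by $2$ at each root. Therefore
\[|\sigma_\omega(K\#T_n)|+\eta_\omega(K\#T_n)\leq2h+(2n+1)\tfrac{\theta}{\pi}+1.\]
For large $n$ this is at most $2n-2h$, and Theorem~\ref{thm:main} applies.
\end{proof}

\section{Proof of Proposition~\ref{prop:surface}}\label{sec:proof}
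Here is an outline. A Seifert matrix gives a Hermitian matrix over $\Lambda$ that presents the Blanchfield pairing, and we reduce the size of this matrix in steps of two. As long as the size exceeds $2\gT(K)$, the form has an isotropic vector over $\Q(t)$. We use it to split off a unimodular plane over $\Lambda[1/N]$, for some integer $N$. For each prime $p$ dividing $N$, we split off an unrelated plane over the $p$-adic completion of $\Lambda$. We do not try to match these planes. Instead, we show that their complements are isometric where both are defined, and glue the complements to a form over $\Lambda$.

The link with surfaces is the following result.

\begin{thm}[{Feller and Lewark~\cite[Theorem~1.1]{FL19}}]\label{thm:FL}
For a knot $K$ and an integer $g\geq0$, the following are equivalent.
\begin{enumerate}
\item $K$ bounds a locally flat surface $F\subset B^4$ of genus $g$ with $\pi_1(B^4\setminus F)\cong\Z$.
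\item $K$ and a knot with Alexander polynomial $1$ form the boundary of a connected, oriented surface of genus $g$ in $S^3$.
\item Changing $g$ positive and $g$ negative crossings turns $K$ into a knot with Alexander polynomial $1$.
\item The Blanchfield pairing of $K$ is presented by a Hermitian matrix $A(t)$ of size $2g$ over $\Lambda$ such that $A(1)$ has signature zero.
\end{enumerate}
\end{thm}

We fix some terminology. Let $R$ be a domain with an involution and with fraction field $Q$. On rings that contain $t$, the involution is $t\mapsto t^{-1}$. We call an element \emph{symmetric} if the involution fixes it, and we put
\[u=(1-t)(1-t^{-1})=(1-t)+(1-t^{-1}).\]
A \emph{lattice} over $R$ is a finitely generated projective module $L$ with a Hermitian form $\la\,,\ra$ that is linear in the second variable and non-singular over $Q$. Put
\[L^\#=\{v\in L\otimes Q\mid\la L,v\ra\subset R\},\qquad\partial L=L^\#/L.\]
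The module $\partial L$ carries a pairing with values in $Q/R$. If $L$ is free, this is the pairing presented by a Gram matrix of $L$. The lattice is \emph{unimodular} if $\partial L=0$. A \emph{hyperbolic pair} consists of isotropic vectors $e,f$ with $\la e,f\ra=1$, and its span is a \emph{hyperbolic plane}. We write $L(\omega)$ and $v(\omega)$ for the result of setting $t=\omega$.

We call $x\in L$ \emph{reducing} if $\la x,x\ra=0$ and $\la x,L\ra=R$. In this case put
\[L_x=x^\perp/Rx.\]
If $\la x,y\ra=1$, then $x$ and $y$ span a unimodular plane $P$, which is hyperbolic if $2$ is invertible. We have $L=P\perp P^\perp$, and $P^\perp$ maps isometrically onto $L_x$. So $L_x$ is a lattice whose rank is smaller by two. The surjections from $L^\#\cap x^\perp$ to $\partial L_x$ and to $\partial L$ have the same kernel. They define a canonical isometry $\partial L_x\cong\partial L$, which is compatible with flat extension of scalars.

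For reducing vectors $x$ and $y$, write $x\sim y$ if some isometry $L_x\to L_y$ commutes with these identifications with $\partial L$. This is an equivalence relation, and it has two immediate properties.
\begin{itemize}
\item[(a)] If $\la x,y\ra=1$, then $x\sim y$, because $L_x$ and $L_y$ are both identified with $P^\perp$.
\item[(b)] If an isometry $\gamma$ of $L$ induces the identity on $\partial L$, then $x\sim\gamma x$.
\end{itemize}

Our first lemma is a variant of the transitivity argument of Eichler and Wall; compare~\cite{Wall}.

\begin{lemma}\label{lem:unique}
Let $R$ be a principal ideal domain in which $2$ is invertible. If a lattice $L$ over $R$ contains two orthogonal hyperbolic planes, then all its reducing vectors are equivalent.
\end{lemma}
\begin{proof}
For an isotropic $f\in L$ and a vector $w\in L$ orthogonal to $f$, the Eichler transformation
\[E_{f,w}(v)=v+\la f,v\ra w-\la w,v\ra f-\tfrac12\la w,w\ra\la f,v\ra f\]
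is an isometry of $L$. The formula shows that it induces the identity on $\partial L$.

Let $(e_1,f_1)$ and $(e_2,f_2)$ be orthogonal hyperbolic pairs, and let $H$ be their span. An isometry of $H$, extended by the identity on $H^\perp$, induces the identity on $\partial L$. By~(b), replacing the two pairs by two other orthogonal hyperbolic pairs in $H$ does not change the equivalence class of $e_1$.

Let $x$ be reducing. We show that $x\sim e_1$. As $R$ is a principal ideal domain, a change of the basis $f_1,f_2$, together with the dual change of $e_1,e_2$, achieves $\la x,f_2\ra=0$.

Suppose first that $\la x,e_1\ra=\la x,f_1\ra=0$. Then $\la x,w\ra=1$ for some $w$ orthogonal to $e_1$ and $f_1$. Hence $\la x,E_{f_1,w}(e_1)\ra=1$, and $x\sim e_1$ by~(a) and~(b).

Otherwise, after possibly exchanging $e_1$ and $f_1$, we have $a=\la x,e_1\ra\neq0$. Put $b=\la x,e_2\ra$. Choose $w_0\in\{e_2,f_2\}^\perp$ such that $\la x,w_0\ra$ generates the ideal $\la x,\{e_2,f_2\}^\perp\ra$. Since $x$ is reducing and $\la x,f_2\ra=0$, the elements $b$ and $\la x,w_0\ra$ are coprime. Let $w$ be $w_0$ times the product of the primes that divide $a$ but not $b$, and put $E=E_{f_2,w}$. Then
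\[\la x,Ee_1\ra=a\quad\text{and}\quad\la x,Ee_2\ra=b+\la x,w\ra\]
are coprime. So $\la x,Ee\ra=1$ for some $e=\alpha e_1+\beta e_2$. The coefficients $\alpha,\beta$ are coprime, so $e$ is the image of $e_1$ under an isometry of $H$. We conclude that $x\sim Ee\sim e\sim e_1$.
\end{proof}

We turn to the existence of reducing vectors. The following form of Hensel's lemma also works in residue characteristic $2$.

\begin{lemma}\label{lem:hensel}
Let $R$ be a commutative $\Lambda$-algebra with involution that is $\pi$-adically complete for a symmetric element $\pi$. Let $v,z$ be vectors in a Hermitian $R$-module with
\[\la v,z\ra=1,\qquad\la v,v\ra=ua,\qquad a\la z,z\ra\in\pi R,\]
where $a$ is symmetric. Then there is a reducing vector congruent to $v$ modulo $1-t$.
\end{lemma}
\begin{proof}
The map $s\mapsto-1-a\la z,z\ra s^2$ is a $\pi$-adic contraction that preserves symmetric elements. Let $s$ be its fixed point, and put $x=v+(1-t)as\,z$. Then
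\[\la x,x\ra=ua\left(1+s+a\la z,z\ra s^2\right)=0.\]
Moreover, $\la x,z\ra\equiv1$ modulo $\pi$, so $\la x,z\ra$ is a unit.
\end{proof}

For a field $k$, the symmetric elements of $k[t^{\pm1}]$ form the polynomial ring $k[u]$. Given a lattice $M$ over $k[t^{\pm1}]$ and a monic prime $\pi$ of $k[u]$, let $M_\pi$ denote the $\pi$-adic completion of $M$.

\begin{lemma}\label{lem:approx}
Let $M$ be a lattice of rank at least $2$ over $k[t^{\pm1}]$ that is isotropic over $k(t)$. Let $S$ be a finite set of primes of $k[u]$ that contains the prime factors of $\det M$. Suppose that $M_\pi$ contains a reducing vector $v_\pi$ for each $\pi\in S$. Then $M$ contains a reducing vector that is a unit multiple of $v_\pi$ modulo $\pi$ for each $\pi\in S$.
\end{lemma}
\begin{proof}
View $q(v)=\la v,v\ra$ as a quadratic form over $k(u)$ on $M\otimes k(t)$. Its polar form is non-singular, because $k(t)$ is separable over $k(u)$. Since $q$ is isotropic, there are coordinates in which
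\[q(a,c,w)=ac+q(w),\]
where $w$ lies in a non-zero, non-singular quadratic space. The zeros with $c\neq0$ are parametrized by the pairs $(c,w)$ with $c\neq 0$.

Over each completion of $k(u)$, every non-trivial zero is a limit of zeros with $c\neq0$. Indeed, a zero $(a,0,w)$ with $w\neq0$ is the limit of $(a,\varepsilon,w-a\varepsilon w')$ as $\varepsilon\to0$, where $w'$ is isotropic and has polar pairing $1$ with $w$. A zero $(a,0,0)$ is the limit of $(a,-\varepsilon^2q(w_0)/a,\varepsilon w_0)$, where $q(w_0)\neq0$.

By weak approximation in $k(u)$, there is thus an isotropic $x\in M\otimes k(t)$ with $x\in v_\pi+\pi M_\pi$ for all $\pi\in S$. Rescale $x$ to a primitive vector of $M$, which is possible as $k[t^{\pm1}]$ is a principal ideal domain. At the primes above $S$, the vector was already reducing, and hence primitive. So the scalar is a unit at these primes, and $\la x,M\ra$ lies in none of them. At every other prime, $M$ is unimodular and $x$ is primitive. Hence $\la x,M\ra$ is the unit ideal.
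\end{proof}

\begin{lemma}\label{lem:local}
Let $M$ be a lattice over $k[t^{\pm1}]$, and assume one of the following.
\begin{itemize}
\item $k=\F_p$, and the form has rank at least $3$ modulo every maximal ideal.
\item $k=\Q$, the form has rank at least $5$ modulo every maximal ideal, and $M(\omega)$ contains both positive and negative vectors for every $\omega\in S^1$.
\end{itemize}
Then $M_\pi$ contains a reducing vector for each prime $\pi\neq u$ of $k[u]$.
\end{lemma}
\begin{proof}
Let $E$ be the quotient of $k[t^{\pm1}]$ by the radical of $(\pi)$. It suffices to find a reducing vector in $M\otimes E$. Indeed, a lift $v\in M$ of it has $\la v,v\ra\in\pi k[u]$ and satisfies $\la v,z\ra=1$ for some $z\in M_\pi$. Since $u$ is a $\pi$-adic unit, Lemma~\ref{lem:hensel} then applies.

Suppose that $E$ is a product of two fields exchanged by the involution. Then $M\otimes E=M_1\times M_2$, and the form amounts to a pairing between $M_1$ and $M_2$ of rank at least $3$. Choose $v_1\in M_1$ and $v_2\in M_2$ that pair to zero and lie outside the two kernels of the pairing. Then $(v_1,v_2)$ is reducing.

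Otherwise $E$ is a field. Let $E_0$ be the subfield of symmetric elements. We need a non-trivial zero of the quadratic form $\la v,v\ra$ over $E_0$ on the non-singular quotient of $M\otimes E$. If $k=\F_p$, this form has at least three variables, and the Chevalley--Warning theorem provides a zero.

If $k=\Q$, the form has at least five variables. By the Hasse--Minkowski theorem, it suffices to check that it is indefinite at each real place of $E_0$. If the place splits into two real places of $E$, then the form is hyperbolic there. If not, it extends to an embedding of $E$ in $\mathbb{C}$ that carries the involution to complex conjugation. Then $t$ maps to a point $\omega\in S^1$, and the form is indefinite by the assumption on $M(\omega)$.
\end{proof}

Let $R_p$ be the $p$-adic completion of $\Lambda$. It is a regular Noetherian domain of dimension $2$, and $p$ lies in all its maximal ideals. Finitely generated projective $R_p$-modules are free, since they are free modulo $p$. Hence $R_p$ is a unique factorization domain. The ring $R_p[1/p]$ is then a unique factorization domain of dimension $1$, that is, a principal ideal domain.

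\begin{lemma}\label{lem:padic}
Let $M$ be a lattice over $R_p$ whose form has rank at least $3$ modulo every maximal ideal. Suppose that $M(1)$ is unimodular over $\Z_p$ and contains a hyperbolic pair $e,f$. Then $M$ contains a reducing vector $x$ with $x(1)=e$.
\end{lemma}
\begin{proof}
The quotient $M'=M/pM$ is a lattice over $\F_p[t^{\pm1}]$, since its determinant does not vanish at $t=1$. We use the following observation twice, first in the $u$-adic completion $M'_u$ and then in $M$.

Suppose that $v(1)=e$ and $\la v,z_0\ra=1$. Choose $\tilde f$ with $\tilde f(1)=f$, and put $z=\tilde f+(1-\la v,\tilde f\ra)z_0$. Then $\la v,z\ra=1$ and $z(1)=f$. A symmetric element that vanishes at $t=1$ is $u$ times a symmetric element. So
\begin{equation}\label{eq:ab}
\la v,v\ra=ua\quad\text{and}\quad\la z,z\ra=ub\quad\text{with $a,b$ symmetric.}
\end{equation}

In $M'_u$, any lift $v$ of $e$ pairs to a unit with a lift of $f$. By~\eqref{eq:ab} and Lemma~\ref{lem:hensel} with $\pi=u$, the module $M'_u$ contains a reducing vector whose value at $t=1$ is $e$ modulo $p$. At all other primes, Lemma~\ref{lem:local} provides a reducing vector. Moreover, $M'$ is isotropic over $\F_p(t)$: the quadratic form $\la v,v\ra$ over $\F_p(u)$ has at least six variables, and by the Tsen--Lang theorem five suffice. By Lemma~\ref{lem:approx}, applied with $u\in S$, the lattice $M'$ contains a reducing vector $x'$ with $x'(1)\in\F_p^\times e$. After rescaling, $x'(1)=e$ modulo $p$.

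Lift $x'$ to $v\in M$ with $v(1)=e$. Since $p$ lies in every maximal ideal, $\la v,M\ra=R_p$, and the observation applies. The element $\la v,v\ra=ua$ vanishes modulo $p$, and hence so does $a$. Lemma~\ref{lem:hensel} with $\pi=p$ gives the required vector.
\end{proof}

We can now carry out the reduction step.

\begin{lemma}\label{lem:step}
Let $L$ be a free lattice of rank $n$ over $\Lambda$ such that $L(1)$ is unimodular of signature zero. Assume that
\begin{itemize}
\item[(i)] $L$ is isotropic over $\Q(t)$,
\item[(ii)] $L(\omega)$ contains both positive and negative vectors for every $\omega\in S^1$, and
\item[(iii)] $\partial L$ is generated by at most $n-5$ elements.
\end{itemize}
Then there is a free lattice $L'$ of rank $n-2$ over $\Lambda$ such that $\partial L'$ is isometric to $\partial L$, and $L\otimes\Q[t^{\pm1}]$ is the orthogonal sum of $L'\otimes\Q[t^{\pm1}]$ and a hyperbolic plane.
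\end{lemma}
\begin{proof}
By~(iii), a Gram matrix of $L$ has rank at least $5$ under every homomorphism from $\Lambda$ to a field.

\emph{Away from finitely many primes.} As $L(1)$ is unimodular, $u$ does not divide $\det L$. By Lemmas~\ref{lem:approx} and~\ref{lem:local}, the lattice $L\otimes\Q[t^{\pm1}]$ contains a reducing vector $x$. Choose an integer $N\geq2$ such that $x$ is a reducing vector of $L[1/N]$.

\emph{At a prime $p$ dividing $N$.} The integral lattice $L(1)$ is unimodular of signature zero and rank at least $6$. By the classification of indefinite unimodular forms, it contains two orthogonal hyperbolic pairs $(e_1,f_1)$ and $(e_2,f_2)$. Lemma~\ref{lem:padic} gives a reducing vector $x_p\in L\otimes R_p$ with $x_p(1)=e_1$.

The lattice $(L\otimes R_p)_{x_p}$ has rank at least $3$ modulo every maximal ideal. Its value at $t=1$ is unimodular and contains the pair $e_2,f_2$. By Lemma~\ref{lem:padic}, it too contains a reducing vector. It follows that $L\otimes R_p[1/p]$ contains two orthogonal hyperbolic planes. By Lemma~\ref{lem:unique}, we have $x\sim x_p$ over $R_p[1/p]$. So there is an isometry
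\[\varphi_p\colon L[1/N]_x\otimes R_p[1/p]\longrightarrow(L\otimes R_p)_{x_p}\otimes R_p[1/p]\]
that commutes with the identifications with $\partial L\otimes R_p[1/p]$.

\emph{Gluing.} Let $\widehat R=\prod_{p\mid N}R_p$ be the $N$-adic completion of $\Lambda$. The formal gluing theorem~\cite[Tag~05E5]{Stacks} says that extension of scalars is an equivalence from $\Lambda$-modules to triples consisting of a $\Lambda[1/N]$-module, an $\widehat R$-module, and an isomorphism between their extensions to $\widehat R[1/N]$. Let $L'$ be the $\Lambda$-module that corresponds to the triple
\[\Bigl(L[1/N]_x,\ \prod_{p\mid N}(L\otimes R_p)_{x_p},\ (\varphi_p)_{p\mid N}\Bigr).\]
The ring $\Lambda[1/N]\times\widehat R$ is faithfully flat over $\Lambda$, so $L'$ is finitely generated and projective of rank $n-2$. Finitely generated projective $\Lambda$-modules are free~\cite{Swan}. The maps $\varphi_p$ are isometries, and $\Lambda$ is the fibre product of $\Lambda[1/N]$ and $\widehat R$ over $\widehat R[1/N]$. Hence the given forms define a $\Lambda$-valued Hermitian form on $L'$. By construction, $L'\otimes\Q[t^{\pm1}]=(L\otimes\Q[t^{\pm1}])_x$, which proves the last assertion of the lemma.

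We have isometries from $\partial L'$ to $\partial L$ over $\Lambda[1/N]$ and over $\widehat R$. They agree over $\widehat R[1/N]$ by the choice of the $\varphi_p$. By the gluing theorem, they come from an isomorphism of $\Lambda$-modules $\partial L'\to\partial L$. Both pairings take values in the module $(\det L)^{-1}\Lambda/\Lambda$, which injects into its extension to $\Lambda[1/N]\times\widehat R$ by faithful flatness. Therefore this isomorphism is an isometry.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:surface}]
Choose a Seifert surface for $K$ of genus $h\geq g$. In a symplectic basis, its Seifert matrix has the form
\[V=\begin{pmatrix}B&C+I\\C^T&D\end{pmatrix},\]
with blocks of size $h$ and with $B$ and $D$ symmetric matrices. By~\cite[Proposition~2.1]{BF1}, the Blanchfield pairing of $K$ is presented by the Hermitian matrix
\[A(t)=\begin{pmatrix}B&-tI+(1-t)C\\-t^{-1}I+(1-t^{-1})C^T&uD\end{pmatrix}.\]
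Other conventions change $A$ by a sign or a transposition, which does not affect the argument. The matrix $A(1)$ is unimodular of signature zero. For the block diagonal matrix $P$ with blocks $(1-t)^{-1}I$ and $I$, we have
\[A(t)=\overline P^{\,T}\left((1-t)V+(1-t^{-1})V^T\right)P.\]
So the lattice $L$ with Gram matrix $A$, of rank $n=2h$, has the following properties.
\begin{itemize}
\item $\partial L$ is isometric to the Blanchfield pairing of $K$.
\item $L(1)$ is unimodular of signature zero.
\item $L(\omega)$ has signature $\sigma_\omega(K)$ and nullity $\eta_\omega(K)$ for all $\omega\in S^1\setminus\{1\}$.
\item $L\otimes\Q(t)$ has Witt index at least $\frac n2-\gT(K)$.
\end{itemize}

Now let $L$ be any free lattice with these four properties and with rank $n\geq2g+2$. The three assumptions on $g$ give
\[\tfrac n2-\gT(K)\geq1,\qquad|\sigma_\omega(K)|<n-\eta_\omega(K),\qquad m(K)\leq n-5.\]
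These imply (i), (ii) and (iii) of Lemma~\ref{lem:step}, respectively; at $\omega=1$, condition~(ii) holds by the second property.

The resulting lattice $L'$ of rank $n-2$ again has the four properties. Indeed, removing a hyperbolic plane over $\Q[t^{\pm1}]$ preserves all signatures and nullities and lowers the Witt index by one. Moreover, $L'(1)$ is unimodular because $\partial L'/(t-1)\cong\partial L/(t-1)=0$.

After $h-g$ steps we reach a Hermitian matrix of size $2g$ that presents the Blanchfield pairing of $K$ and has signature zero at $t=1$. Theorem~\ref{thm:FL} provides the required surface.
\end{proof}

\section{Explicit example: Sums of twist knots and a torus knot}\label{sec:example}
We exhibit one family on both sides of the threshold. Let $J$ be the twist knot with Seifert matrix
\[\begin{pmatrix}-1&1\\0&6\end{pmatrix}.\]
The vector $(3,1)$ is isotropic, so $J$ is algebraically slice. Its Alexander module is $\Lambda/\bigl((2t-3)(3t-2)\bigr)$. It is one of the knots that Casson and Gordon proved not to be slice~\cite{CG}. In fact, its stable topological slice genus is positive~\cite{Iltgen}: there is a $c>0$ with $\gtop(aJ)\geq ca$ for all $a\geq1$, where $aJ$ is the connected sum of $a$ copies of $J$.

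Consider $K_{a,n}=aJ\#T_n$ for $a,n\geq1$. Its Alexander polynomial has degree $2(a+n)$ and no multiple root on the unit circle. We have
\[\gT(K_{a,n})=n\qquad\text{and}\qquad a\leq m(K_{a,n})\leq a+1.\]
The degree bound of~\cite{Feller} gives $\gtop(K_{a,n})\leq a+n$, which is the Seifert genus. Theorem~\ref{thm:main} gives
\[\gtop(K_{a,n})=n\qquad\text{if }2n\geq a+4.\]
So the summand $aJ$ contributes nothing, although its own slice genus grows linearly with $a$. On the other hand, the triangle inequality gives
\[\gtop(K_{a,n})\geq ca-n>n\qquad\text{if }2n<ca.\]
Hence $m(K)+3$ cannot be replaced in Theorem~\ref{thm:main} by any sublinear function of $m(K)$.

Theorem~\ref{thm:main} has no smooth counterpart. By Rudolph's work~\cite{Rudolph83,Rudolph93}, the Seifert matrix of $K_{a,n}$ is realized by a quasipositive surface, and the boundary of that surface has smooth slice genus $a+n$. For $2n\geq a+4$, its topological slice genus is $n$.

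\begin{thebibliography}{99}
\bibitem{BBL} S.~Baader, I.~Banfield and L.~Lewark, \emph{Untwisting 3-strand torus knots}, Bull. Lond. Math. Soc. \textbf{52} (2020).
\bibitem{BFLL} S.~Baader, P.~Feller, L.~Lewark and L.~Liechti, \emph{On the topological 4-genus of torus knots}, Trans. Amer. Math. Soc. \textbf{370} (2018).
\bibitem{BF1} M.~Borodzik and S.~Friedl, \emph{The unknotting number and classical invariants, I}, Algebr. Geom. Topol. \textbf{15} (2015).
\bibitem{BF2} M.~Borodzik and S.~Friedl, \emph{The unknotting number and classical invariants, II}, Glasg. Math. J. \textbf{56} (2014).
\bibitem{BP} M.~Borodzik and W.~Politarczyk, \emph{Norm groups of orders and the algebraic unknotting number}, arXiv:2611.34200.
\bibitem{CG} A.~J.~Casson and C.~McA.~Gordon, \emph{Cobordism of classical knots}, in: \`A la recherche de la topologie perdue, Progr. Math. \textbf{62}, Birkh\"auser, 1986.
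\bibitem{Feller} P.~Feller, \emph{The degree of the Alexander polynomial is an upper bound for the topological slice genus}, Geom. Topol. \textbf{20} (2016).
\bibitem{FL18} P.~Feller and L.~Lewark, \emph{On classical upper bounds for slice genera}, Selecta Math. \textbf{24} (2018).
\bibitem{FL19} P.~Feller and L.~Lewark, \emph{Balanced algebraic unknotting, linking forms, and surfaces in three- and four-space}, arXiv:1905.08305.
\bibitem{Freedman} M.~H.~Freedman, \emph{The topology of four-dimensional manifolds}, J. Differential Geom. \textbf{17} (1982).
\bibitem{FQ} M.~H.~Freedman and F.~Quinn, \emph{Topology of 4-manifolds}, Princeton University Press, 1990.
\bibitem{Gilmer} P.~M.~Gilmer, \emph{On the slice genus of knots}, Invent. Math. \textbf{66} (1982).
\bibitem{Iltgen} D.~Iltgen, \emph{A lower bound on the stable 4-genus of knots}, arXiv:2005.10197.
\bibitem{LM} L.~Lewark and D.~McCoy, \emph{On calculating the slice genera of 11- and 12-crossing knots}, arXiv:1508.01098.
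\bibitem{Livingston} C.~Livingston, \emph{Knot 4-genus and the rank of classes in $W(\Q(t))$}, arXiv:0912.1022.
\bibitem{OF} S.~Yu.~Orevkov and V.~Florens, \emph{Seifert forms and slice Euler characteristic of links}, arXiv:2405.14076.
\bibitem{Rudolph83} L.~Rudolph, \emph{Constructions of quasipositive knots and links, I}, in: Knots, braids and singularities, Monogr. Enseign. Math. \textbf{31}, 1983.
\bibitem{Rudolph93} L.~Rudolph, \emph{Quasipositivity as an obstruction to sliceness}, Bull. Amer. Math. Soc. \textbf{29} (1993).
\bibitem{Stacks} The Stacks Project Authors, \emph{The Stacks Project}, section ``Formal glueing of module categories''.
\bibitem{Swan} R.~G.~Swan, \emph{Projective modules over Laurent polynomial rings}, Trans. Amer. Math. Soc. \textbf{237} (1978).
\bibitem{Taylor} L.~R.~Taylor, \emph{On the genera of knots}, in: Topology of low-dimensional manifolds, Lecture Notes in Math. \textbf{722}, Springer, 1979.
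\bibitem{Wall} C.~T.~C.~Wall, \emph{On the orthogonal groups of unimodular quadratic forms}, Math. Ann. \textbf{147} (1962).
\bibitem{Yanagida} K.~Yanagida, \emph{Blanchfield pairings from the Burau representation and the topological slice genus of positive 3-braid knots}, arXiv:2612.02280.
\end{thebibliography}
\end{document}
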